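\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Stable absolute continuity of self-similar measures]
{Stable absolute continuity of self-similar measures in dimension three and higher}
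\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu$ be the self-similar measure on $\R^d$, $d\ge3$, given by maps $g_i(x)=r_iU_ix+t_i$ and weights $p_i$. We prove that $\nu$ is absolutely continuous on an \emph{open} subset of full measure of the whole super-critical region. Thus the singular parameters are nowhere dense there, and typical absolute continuity survives every small perturbation of the ratios, rotations, translations and weights. No Diophantine or spectral gap condition is imposed on the perturbed system. In particular, this solves the problem of typical absolute continuity in higher dimensions left open by Solomyak and \'Spiewak. The main step is a stability criterion, which is derived from the uniform Tits alternative by induction on scales.
\end{abstract}
\maketitle

\section{Introduction and main results}

A self-similar measure can be absolutely continuous only if its pieces carry enough entropy to fill the ambient space. A strict surplus of entropy is expected to be sufficient, apart from rare coincidences. This has been confirmed for almost every choice of contractions on the line by Saglietti, Shmerkin and Solomyak \cite{SSS}, and on the plane by Solomyak and \'Spiewak \cite{SSp}.

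These theorems leave two questions. The first, raised in \cite{SSp}, is whether they hold in dimension $d\ge3$, where rotations do not commute. The second is whether absolute continuity is a robust property: a null set of exceptions may still be topologically generic. We answer both questions affirmatively for $d\ge3$. Non-commutativity, which obstructs the earlier method, is the source of the robustness.

\subsection{Absolute continuity on an open set of full measure}

Fix $d\ge3$ and $m\ge2$. A \emph{parameter} is a quadruple $\ba=(r,U,t,p)$, where $r\in(0,1)^m$, $U\in SO(d)^m$, $t\in(\R^d)^m$, and $p$ is a probability vector with positive entries. It determines maps $g_i(x)=r_iU_ix+t_i$ and a unique probability measure $\nu=\nu_\ba$ with $\nu=\sum_ip_i\,g_i\nu$, where $g\nu$ denotes the push-forward. The similarity dimension and the super-critical region are
\[
s(r,p)=\frac{\sum_ip_i\log p_i}{\sum_ip_i\log r_i},\qquad \mathcal R=\{\ba: s(r,p)>d\}.
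\]
If $s(r,p)<d$, then $\nu$ is singular. We call $U$ \emph{free and dense} if $U_1,\dots,U_m$ freely generate a dense free subgroup of $SO(d)$. Almost every $U$ has this property \cite{Au,Ep}.

\begin{thm}\label{thm:main}
There is an open set $\cU\subset\mathcal R$ with the following properties.
\begin{enumerate}
\item[(i)] For every $\ba\in\cU$ the measure $\nu_\ba$ is absolutely continuous. Its density is a continuous function of $\ba\in\cU$ with values in $L^1(\R^d)$.
\item[(ii)] Fix distinct translations $t_1,\dots,t_m$, weights $p$, and a free and dense $U$. Then $(r,U,t,p)\in\cU$ for Lebesgue almost every $r$ with $s(r,p)>d$.
\end{enumerate}
In particular, $\cU$ has full measure in $\mathcal R$, and the singular parameters are nowhere dense in $\mathcal R$.
\end{thm}

\begin{cor}\label{cor:sets}
Among the systems $(r,U,t)$ with $\sum_ir_i^d>1$, those whose attractor has positive Lebesgue measure contain an open set of full measure.
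\end{cor}

Being open, $\cU$ contains parameters that are approximated arbitrarily fast by algebraic coincidences. Such parameters can be responsible for singularity: Simon and V\'ag\'o \cite{SV} found super-critical one-parameter families on the line whose singular parameters form a dense $G_\delta$ set.

The theorem does not identify $\cU$. We do not prove that \emph{every} super-critical system with dense rotations and without exact overlaps has an absolutely continuous measure.

\subsection{Background}

Solomyak \cite{So1} proved almost sure absolute continuity of Bernoulli convolutions by transversality, a method that usually reaches only part of the parameter space. After Hochman's work on dimension \cite{H1,H2}, Shmerkin \cite{Sh} obtained absolute continuity by convolving a measure of full dimension with one of power Fourier decay. The papers \cite{SSS,SSp} bring non-homogeneous measures into this framework by disintegrating them into random convolutions. As explained in \cite[Section 1.3]{SSp}, the disintegration loses all the entropy when the rotations generate a free group. For $d\ge3$, Solomyak \cite{So2} treated typical \emph{homogeneous} measures, for which all the linear parts coincide.

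The closest results for non-commuting rotations are the following. Lindenstrauss and Varj\'u \cite{LV} proved absolute continuity when the rotations have a spectral gap and the ratios are close to $1$. A spectral gap is known for algebraic generators of a dense subgroup, but not for almost every tuple, nor for any open set of tuples. Kittle and Kogler \cite{KK1} gave an explicit criterion, which requires a separation condition and a similarity dimension that is large in terms of the rate of separation. Neither result covers the whole region $s>d$ or allows arbitrary perturbations of the rotations. Separation conditions were recently removed from the \emph{dimension} theory on the line \cite{OA,KK2}.

\subsection{Strategy of the proof}

We estimate the $L^1$ norm of $\Delta_k\nu$, the part of $\nu$ with frequencies of size about $e^k$. We first find smooth measures by varying the parameter, and then show that smoothness spreads to a neighbourhood.

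The second step is the main one. A perturbation of a smooth measure looks smooth down to some scale $e^{-k}$, and we must pass from $k$ to a large power of $k$. Since $s>d$, three cylinder maps nearly coincide, and their quotients $\gamma_2,\gamma_3$ are isometries generating a free group. Suppose that the high frequencies of $\nu$ decay too slowly. Then each long window of scales supplies a vector that is almost invariant under $\gamma_2,\gamma_3$. This vector is made almost orthogonal to itself by any isometry whose distance to the identity lies in that window. The tensor product of these vectors over all windows is still almost invariant, and it detects isometries at all these scales at once. This forces the random walk generated by $\gamma_2,\gamma_3$ to return extremely close to the identity too often, contrary to Breuillard's uniform Tits alternative \cite{Br}. In this way a spectral gap is replaced by a lower bound for a sum of gaps over many scales.

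For the first step we multiply all ratios by a parameter $\lambda$. Hochman's theorem bounds the number of cylinders meeting at a point, and the Remez inequality shows that most of them move with different velocities as $\lambda$ varies. Averaging over $\lambda$ then gives cancellation.

Several tools are borrowed. Tensor powers are a classical way to improve the decay of matrix coefficients \cite{CHH}. Adding up contributions from many scales is central in \cite{KK1,KK2}. Jin and Sahlsten \cite{JS} used Varj\'u's weak spectral gap \cite{Va} to prove absolute continuity of projections. Averaging Littlewood--Paley pieces over a parameter goes back to Peres and Schlag \cite{PS}, and Lemma \ref{lem:multi} is in the spirit of local entropy averages \cite{HS}.

\subsection{Stability and typical smoothness}

For a function $f$ on $\R^d$ and $k\in\R$, write $f_k(x)=e^{dk}f(e^kx)$ and $\widehat f(\xi)=\int f(x)e^{-i\xi\cdot x}dx$. Fix a radial Schwartz function $\Phi$ with $\widehat\Phi=1$ on $\{|\xi|\le1\}$ and $\widehat\Phi=0$ on $\{|\xi|\ge2\}$. Put
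\[
\Delta_k\mu=\mu*(\Phi_{k+1}-\Phi_k),\qquad A(k)=A_\ba(k)=\sup_{k'\ge k}\|\Delta_{k'}\nu_\ba\|_1 .
\]
If $\sum_{k\in\mathbb N}A(k)<\infty$, then $\nu*\Phi_k$ converges in $L^1$, so $\nu$ is absolutely continuous. The two steps above are the following theorems.

\begin{thm}\label{thm:stable}
There is an integer $b=b(d)$ such that the following holds. Let $\ba\in\mathcal R$ have free and dense rotations, and suppose that $A_\ba(k)=O(k^{-b-2})$. Then $A_{\ba'}(k)=O(\exp(-k^{1/b}))$ uniformly for all $\ba'$ in a neighbourhood of $\ba$.
\end{thm}

\begin{thm}\label{thm:typical}
Fix distinct translations, weights $p$, rotations generating a dense subgroup of $SO(d)$, and $\varrho\in(0,1]^m$ with $\max_i\varrho_i=1$. For almost every $\lambda\in(0,1)$ with $s(\lambda\varrho,p)>d$, the measure with ratios $r=\lambda\varrho$ satisfies $A(k)=O(e^{-ck})$ for some $c>0$.
\end{thm}

\section{Preliminaries}

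Logarithms are natural. We identify absolutely continuous measures with their densities. Put $\ell_i=-\log r_i$, and let $\ell_*$ be an upper bound for the $\ell_i$ over the parameters under consideration. For a word $w=w_1\dots w_n$ we write $g_w=g_{w_1}\circ\dots\circ g_{w_n}$, define the products $r_w,U_w,p_w$ similarly, and put $\ell_w=-\log r_w$. The \emph{type} of a word records how many times each letter occurs. Under $\PP$ and $\E$, letters are independent with law $p$. For an infinite word $\omega$, with prefixes $\omega|n$, the point $X_\omega=\lim_n g_{\omega|n}(0)$ has law $\nu$. The uniform probability measure on $S^{d-1}$ is $\sigma$.

\subsection{Smoothing at a given scale}

For radial $f\in L^1$, self-similarity gives
\begin{equation}\label{eq:ss}
\nu*f_k=\sum_ip_i\,g_i(\nu*f_{k-\ell_i}).
\end{equation}
Hence the supremum defining $A(k)$ is attained in $[k,k+\ell_*]$. It follows that $A_\ba(k)$ is continuous in $\ba$, as is $\nu_\ba*\Phi_k\in L^1$.

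\begin{lem}\label{lem:kernel}
Let $f$ be a probability density with $\int|x|f<\infty$ and $\nabla f\in L^1$. If $k\in\mathbb N$ and $2k\le k'\le9k$, then $\|\nu*f_{k'}-\nu*\Phi_k\|_1=O_f(kA(k)+e^{-k})$.
\end{lem}
\begin{proof}
We have $\|\nu*\Phi_{10k}-\nu*\Phi_k\|_1\le9kA(k)$. Convolve with $f_{k'}$, and note that both $\|\Phi_k*f_{k'}-\Phi_k\|_1$ and $\|\Phi_{10k}*f_{k'}-f_{k'}\|_1$ are $O(e^{-k})$.
\end{proof}

The next fact is well known; we need its local uniformity.

\begin{lem}\label{lem:slab}
Suppose that $\supp\nu_\ba$ lies in no hyperplane. There is $\alpha\in(0,1]$ such that, uniformly for parameters near $\ba$, the $\delta$-neighbourhood of any hyperplane has measure $O(\delta^\alpha)$.
\end{lem}
\begin{proof}
The support contains $d+1$ affinely independent points. So there are $N$ and $c>0$ such that, for all nearby parameters, each hyperplane is at distance more than $c$ from $g_w(\supp\nu)$ for some $w$ of length $N$. The supremum $M(\delta)$ of the measures in question therefore satisfies $M(\delta)\le(1-p_{\min}^N)M(\delta/r_{\min}^N)$ for $\delta<c$. Iterate this inequality.
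\end{proof}

\subsection{Equidistribution of rotations}

For a probability measure $\mu$ on $SO(d)$, let $\mathrm{gap}_R(\mu)=1-\max\|\pi(\mu)\|$, the maximum being over non-trivial irreducible representations $\pi$ with highest weight of norm at most $R$. By Varj\'u's theorem \cite[Theorem 6]{Va}, there are $c,R_0$ depending only on $d$ such that, for $R\ge R_0$,
\begin{equation}\label{eq:varju}
\mathrm{gap}_R(\mu)\ge c\,\mathrm{gap}_{R_0}(\mu)(\log R)^{-2}.
\end{equation}
Let $\mathrm{disc}(\mu)$ be the supremum of $|\int G\,d\mu-\int G\,d\mathrm{Haar}|$ over $1$-Lipschitz functions $G$.

\begin{lem}\label{lem:equi}
Suppose that the rotations of $\ba$ generate a dense subgroup. Let $w$ be a random word of length $L$, and let $\mu$ be the conditional law of $U_w$ given $\ell_w$. Then $\E\,\mathrm{disc}(\mu)=O(\exp(-L^{1/5}))$, uniformly for parameters near $\ba$.
\end{lem}
\begin{proof}
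Let $\pi$ be non-trivial and irreducible. For a type $\mathbf n$, let $V_{\mathbf n}$ be the space of vectors $v$ for which $\pi(U_a)v$ is the same for all words $a$ of type $\mathbf n$. These spaces decrease as $\mathbf n$ increases, so they equal a fixed $V$ for all large $\mathbf n$. Appending the letter $i$ shows that $\pi(U_i)V\subset V$. Comparing $ij$ with $ji$ shows that the $\pi(U_i)$ commute on $V$. Since the $U_i$ generate a dense subgroup of a perfect group, $V=0$.

Hence there is a type for which the law of $U_a$, with $a$ uniform in that type, has $\mathrm{gap}_{R_0}>0$. This persists uniformly near $\ba$. Cut $w$ into blocks of the corresponding length, and condition on the types of the blocks and on the leftover letters. These data determine $\ell_w$, and $\mathrm{disc}$ is convex, so it suffices to treat the resulting conditional law $\mu'$.

With probability $1-O(e^{-cL})$, at least $cL$ blocks have the chosen type. Take $R=\exp(L^{1/4})$. Then \eqref{eq:varju} gives $\|\pi(\mu')\|\le\exp(-c'L^{1/2})$ for non-trivial $\pi$ of weight at most $R$. Convolving $G$ with the heat kernel at time $1/R$ and using the Peter--Weyl expansion, we get $\mathrm{disc}(\mu')=O(R^{-1/2}+R^{O(1)}\exp(-c'L^{1/2}))$.
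\end{proof}

\subsection{Uniform non-amenability}

We quote two results.
\begin{itemize}
\item There is $\tau=\tau(d)\in(0,1)$ such that, if two elements of $GL_d(\C)$ generate a group that is not virtually solvable, then the simple random walk they generate is at the identity after $n$ steps with probability at most $(1-\tau)^n$ \cite[Theorem 1.1 and Corollary 1.6]{Br}.
\item Let $f_1,\dots,f_s$ be integer polynomials in $v$ variables, of degree at most $D$ and logarithmic height at most $h$, with no common complex zero. Then some non-zero integer equals $\sum q_if_i$, where the integer polynomials $q_i$ have degree $O_v(D^v)$ and logarithmic height $O_v(D^v(h+\log s+D))$ \cite[Theorem 1]{KPS}.
\end{itemize}
The following lemma is a locally uniform version of \cite[Corollary 1.10]{Br}.

\begin{lem}\label{lem:tits}
There is an integer $b_0=b_0(d)$ with the following property. Suppose that a pair in $SO(d)^2$ generates a free group of rank two. For all pairs $W$ in a neighbourhood of it and all $n$ larger than a constant, the simple random walk generated by $W$ is within $\exp(-n^{b_0})$ of the identity after $n$ steps with probability at most $(1-\tau)^n$.
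\end{lem}
\begin{proof}
A virtually solvable subgroup of $GL_d(\C)$ has a triangularizable subgroup of index $O_d(1)$ \cite[Chapters 3 and 10]{We}. So there is a non-trivial group word $w_0$ in two letters that vanishes on all such groups. Some entry $f$ of the matrix $w_0-I$ is bounded away from $0$ near the given pair.

Let $\mathcal W$ be the set of group words of length $n$ with $\|w(W)-I\|\le\exp(-n^{b_0})$. Consider the equations
\[
Z_1^{\mathsf T}Z_1=Z_2^{\mathsf T}Z_2=I,\qquad w(Z_1,Z_2)=I\quad(w\in\mathcal W),\qquad yf(Z_1,Z_2)=1,
\]
in which inverses are written as transposes. There are $O(4^n)$ of them, of degree and logarithmic height $O(n)$. Suppose that they have no complex solution. Evaluating the identity from \cite{KPS} at $(W,1/f(W))$ gives $1\le\exp(O(n^{C})-n^{b_0})$, where $C=C(d)$. This is false for $b_0>C$ and large $n$.

So there is a solution. It generates a group that is not virtually solvable, in which all words of $\mathcal W$ are trivial. Hence $|\mathcal W|\le4^n(1-\tau)^n$.
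\end{proof}

\section{Passing from one scale to the next}

Put $\eta=\tau/20$. In this section the parameter ranges over a compact set $\mathcal K$ of systems with at least three maps, and implied constants may depend on $\mathcal K$.

\begin{assumption}\label{ass}
On $\mathcal K$ we have $r_1=r_2=r_3$, so that $\gamma_j=g_1^{-1}g_j$ is an isometry for $j=2,3$. The conclusions of Lemmas \ref{lem:slab} and \ref{lem:equi} hold uniformly on $\mathcal K$. So does that of Lemma \ref{lem:tits} for the rotation parts of $\gamma_2,\gamma_3$.
\end{assumption}

\begin{prop}\label{prop:step}
Let $b=108(b_0+1)+7$. For all large integers $k$ and all parameters in $\mathcal K$, the conditions
\[
A(k)\le k^{-b-1},\qquad\|\gamma_j(\nu*\Phi_k)-\nu*\Phi_k\|_1\le\eta/2\quad(j=2,3)
\]
imply $A(k^b)\le e^{-k}$.
\end{prop}

We assume these conditions for the rest of the section, and set
\[
T=k^6,\qquad L=T^6,\qquad n=L^3,\qquad M=n^{b_0+1},\qquad k_i=L^2+iT .
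\]
Thus $k_M+\ell_*\le k^b$. The windows of scales are the intervals $[k_{i-1},k_i]$, $1\le i\le M$. We write $\negl$ for a \emph{negligible} quantity, meaning one that is $O_C(e^{-CT})$ for every $C$. Let $B$ be a fixed closed ball about $0$ that is mapped into itself by all $g_i$ and contains the unit neighbourhood of $\supp\nu$. Fix a smooth radial $\psi\ge0$ supported in $\{|x|\le1/10\}$ such that $\phi=\psi^2$ has integral $1$.

\subsection{A weighted transfer operator}

We use an almost stationary reference density. Let $\Lambda$ be the probability density proportional to $(1+|x|^2)^{-d}$, and put
\[
\rho=\nu*\Lambda_{3k},\qquad w_i=p_i\,g_i\rho,\qquad P\rho=\sum_iw_i,\qquad V=\log(P\rho/\rho).
\]
The logarithms of $\rho$, $w_i$ and $P\rho$ are $O(e^{3k})$-Lipschitz. We have $\rho\le e^{O(k)}$ everywhere and $\rho\ge e^{-O(k)}$ on $B$. Since $\Lambda_\ell$ is comparable to $\Lambda$ for bounded $\ell$, we also have $|V|=O(1)$.

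By Lemma \ref{lem:kernel} and \eqref{eq:ss},
\begin{equation}\label{eq:flat}
\|P\rho-\rho\|_1+\|\nu*\phi_{5k}-\rho\|_1=O(k^{-b}),\qquad\|\gamma_j\rho-\rho\|_1\le\eta .
\end{equation}
Replacing $\nu$ first by $\nu*\phi_{5k}$ and then by $\rho$, we deduce that $\int|V|\,d\nu=O(k^{-b})$.

For $z\in\C$ define $h_K^z=\nu*\phi_K$ when $K\le3k$, and
\[
h^z_K=e^{-zV}\sum_ip_i\,g_ih^z_{K-\ell_i}\qquad(K>3k).
\]
By \eqref{eq:ss}, $h_K^0=\nu*\phi_K$ for all $K$. Each $h_K^z$ is supported within $e^{-K}$ of $\supp\nu$. As an $L^1$-valued function of $z$ it is entire and bounded on vertical strips. We will estimate it on two vertical lines and interpolate. Choose an integer $N=O(k)$ with $r_{\max}^N\le e^{-5k}$.

\begin{lem}\label{lem:lines}
Let $3k-\ell_*\le K\le k^b$. If $\Re z=-1/N$, then $\|h_K^z\|_1=O(1)$. If $\Re z=1/2$, then $\int|h_K^z|^2/\rho=O(1)$, and hence $\|h_K^z\|_2\le e^{O(k)}$.
\end{lem}
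\begin{proof}
For $\Re z=1/2$, Cauchy--Schwarz gives $|h_K^z|^2/\rho\le\sum_ip_i\,g_i(|h^z_{K-\ell_i}|^2/\rho)$ when $K>3k$. The claim follows, since $h_K^z=O(\rho)$ for $3k-\ell_*\le K\le3k$.

Let $\Re z=-1/N$. For a random infinite word $\omega$, let $J=O(k^b)$ be the first index with $K-\ell_{\omega|J}\le3k$, and let $Y_j=X_{\omega_{j+1}\omega_{j+2}\dots}$. Unrolling the recursion gives
\[
\|h_K^z\|_1\le\E\exp\Big(\frac1N\sum_{j<J}V(x_j)\Big).
\]
Here $x_J$ is $Y_J$ plus an independent vector of density $\phi_{K-\ell_{\omega|J}}$, and $x_j=g_{\omega_{j+1}}(x_{j+1})$. As $|x_j-Y_j|\le\exp(\ell_{\omega|j}-K)$, summing a geometric series shows that $\sum_{j<J}|V(x_j)-V(Y_j)|=O(1)$.

Up to an error $O(e^{-2k})$, the variable $|V(Y_j)|$ equals $\xi_j=|V(g_{\omega_{j+1}\dots\omega_{j+N}}(0))|$. The $\xi_j$ are bounded and have mean $O(k^{-b})$, so $\E e^{\xi_j}=1+O(k^{-b})$. They are independent within each residue class modulo $N$. H\"older's inequality over these classes gives
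\[
\E\exp\Big(\frac1N\sum_{j\le O(k^b)}\xi_j\Big)\le(1+O(k^{-b}))^{O(k^b)}=O(1).\qedhere
\]
\end{proof}

\subsection{Energy in phase space}

Fix $z$ with $\Re z=1/2$ and $|\Im z|\le k^2$, and write $h_K=h_K^z$. From now on $L^2/2\le K\le k^b$. With $R=\exp(T^{3/2})$, define the windowed Fourier transform
\[
W_Kh(y,\zeta)=\Big(\frac R{2\pi}\Big)^{d/2}\int h(y+Re^{-K}x)\,\psi(x)\,e^{-iR\zeta\cdot x}\,dx .
\]
It is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$. We always restrict it to
\[
Y=\R^d\times\{1/2\le|\zeta|\le7\}.
\]
A similarity $g$ with rotation part $U$ acts on $Y$ by $g(y,\zeta)=(gy,U\zeta)$. We need four properties, with norms of transforms taken in $L^2(Y)$.
\begin{enumerate}
\item[(W1)] $\int_{e^K\le|\xi|\le6e^K}|\widehat h|^2=O(\|W_Kh\|^2)$.
\item[(W2)] $W_K(g_ih)=r_i^{-d}\,(W_{K-\ell_i}h)\circ g_i^{-1}$.
\item[(W3)] $\|W_K(fh)-f(y)W_Kh\|\le Re^{-K}\,\mathrm{Lip}(f)\,\|h\|_2$.
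\item[(W4)] Let $u$ be an isometry moving the points of $B$ by at most $\delta\le e^{-K+O(T)}$. Then $(W_Kh_K)\circ u$ differs from $\exp(ie^K\zeta\cdot(uy-y))\,W_Kh_K$ by a function of negligible norm.
\end{enumerate}
For (W1), note that for fixed $\zeta$ the transform is the Fourier multiplier $(R/2\pi)^{d/2}\widehat\psi(R(\zeta-e^{-K}\xi))$. Property (W2) is a change of variables, and (W3) follows from Plancherel's theorem in $\zeta$. In (W4) both functions vanish for $y\notin B$. Replacing $y$ by $uy$ produces the stated phase and translates $\psi$ by at most $\delta e^K/R$. The variable $\zeta$ moves by $O(\delta)$, and differentiating in $\zeta$ multiplies $\psi(x)$ by $-iRx$. By Plancherel's theorem in $\zeta$, the total error is $O(\delta e^K/R+\delta R)\|h_K\|_2$, which is negligible.

Define the energy density $m_K$ on $Y$ and the energy $\cE(K)$ by
\[
S_K=\frac{W_Kh_K}{\rho(y)},\qquad m_K=\rho\,|S_K|^2,\qquad\cE(K)=\int_Ym_K\le e^{O(k)} .
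\]
Write $S^i=S_{K-\ell_i}\circ g_i^{-1}$. By (W2) and (W3), $m_K$ equals $|\sum_iw_iS^i|^2/P\rho$ up to an error of negligible $L^1$ norm. Lagrange's identity then gives, with the same kind of error,
\begin{equation}\label{eq:rec}
m_K=\sum_ip_i\,g_im_{K-\ell_i}-D_K+\negl,\qquad D_K=\sum_{i<j}\frac{w_iw_j}{P\rho}\,|S^i-S^j|^2 .
\end{equation}

\begin{prop}\label{prop:energy}
We have $\cE(K)\le\exp(-k^3)$ for $k_M\le K\le k_M+\ell_*$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:step} assuming Proposition \ref{prop:energy}]
Since $\widehat\phi$ has no zeros in $\{|\xi|\le6\}$, there is a Schwartz function $\Xi$ with $\Xi*\phi=\Phi_1-\Phi$ and with spectrum in $\{1\le|\xi|\le6\}$. For $K\in[k_M,k_M+\ell_*]$, consider the $L^1(B)$-valued function $z\mapsto e^{z^2}\,\Xi_K*h_K^z$. Its value at $0$ is $\Delta_K\nu$.

On $\Re z=-1/N$ its norm is $O(1)$, by Lemma \ref{lem:lines}. On $\Re z=1/2$ its norm is at most $\exp(-k^3/3)$. This follows from (W1) and Proposition \ref{prop:energy} when $|\Im z|\le k^2$, and from Lemma \ref{lem:lines} and the factor $e^{z^2}$ otherwise. As $N=O(k)$, the three lines theorem gives $\|\Delta_K\nu\|_{L^1(B)}=O(e^{-ck^2})$. The integral of $|\Delta_K\nu|$ outside $B$ is $O(e^{-K})$. Hence $A(k^b)\le A(k_M)\le e^{-k}$.
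\end{proof}

\subsection{Almost invariant vectors}

Suppose that Proposition \ref{prop:energy} fails. Then the non-increasing function
\[
E(K)=\sup\{\cE(K'):K\le K'\le k_M+\ell_*\}
\]
lies between $\exp(-k^3)$ and $e^{O(k)}$ on $[L^2/2,k_M]$. Put $E_i=E(k_i)$ and $\bar E_i=E(k_{i-1}-2\ell_*L)$. We first select a scale in each window at which little energy is lost.

\begin{lem}\label{lem:select}
There are $K_i\in[k_{i-1},k_i+\ell_*]$, $1\le i\le M$, such that
\[
\sum_i\frac{\|D_{K_i+\ell_1}\|_1}{\bar E_i}=O(k^{-3}),\qquad\sum_i\Big(1-\frac{\cE(K_i)}{\bar E_i}\Big)\le L .
\]
\end{lem}
\begin{proof}
By \eqref{eq:rec}, $\cE(K)\le\max_j\cE(K-\ell_j)+\negl$. So there is $K\in[k_i,k_i+\ell_*]$ with $\cE(K)=E_i+\negl$. Let $K(l)=K-\ell_{\omega|l}$ for $l\le J=\lfloor T/\ell_*\rfloor$. Then $K(l)\ge k_{i-1}$, so $\cE(K(l))\le E_{i-1}$. By \eqref{eq:rec},
\[
\E\,\cE(K(j))=E_i+\sum_{l<j}\E\|D_{K(l)}\|_1+\negl\qquad(j\le J).
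\]
Hence the non-negative quantity $J\|D_{K(l)}\|_1+E_{i-1}-\cE(K(l+1))$ has average at most $2(E_{i-1}-E_i)+\negl$ over $\omega$ and $l<J$. Restricting to the event $\omega_{l+1}=1$, we find $K_i=K(l+1)$ with
\[
T\|D_{K_i+\ell_1}\|_1+E_{i-1}-\cE(K_i)=O(E_{i-1}-E_i)+\negl .
\]
Now divide by $\bar E_i\ge E_{i-1}$ and sum. By telescoping,
\[
\sum_i\Big(1-\frac{E_i}{E_{i-1}}\Big)\le\log\frac{E_0}{E_M}=O(k^3),\qquad
\sum_i\Big(1-\frac{E_{i-1}}{\bar E_i}\Big)\le\sum_i\log\frac{\bar E_i}{E_{i-1}}=O\Big(\frac{k^3L}T\Big).
\]
Both claims follow, because $T=k^6$.
\end{proof}

The energy is spread over all directions, in the following sense.

\begin{lem}\label{lem:dom}
Let $G\ge0$ be a function on $\{(y,\zeta)\in Y:y\in B\}$ whose supremum and Lipschitz constant are at most $e^{O(T)}$. Put $G^*(y)=\sup_{1/2\le s\le7}\int G(y,s\theta)\,d\sigma(\theta)$. Then
\[
\frac1{\bar E_i}\int G\,m_{K_i}\le\int G^*\,d\nu+\negl .
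\]
\end{lem}
\begin{proof}
Iterate \eqref{eq:rec} $2L$ times and discard the terms $D_K\ge0$. With $v,w$ independent random words of length $L$,
\[
\int G\,m_{K_i}\le\E\int G(g_{vw}y,U_vU_w\zeta)\,m_{K_i-\ell_v-\ell_w}(y,\zeta)\,dy\,d\zeta+\negl .
\]
Replacing $g_{vw}y$ by $g_v(0)$ costs a negligible amount. Now condition on $v$ and $\ell_w$. This fixes the measure $m_{K_i-\ell_v-\ell_w}$, whose mass is at most $\bar E_i$. By Lemma \ref{lem:equi}, replacing $U_w$ by a Haar-random rotation is negligible too, since $L^{1/5}=T^{6/5}$. We are left with at most $\bar E_i\,\E\,G^*(g_v(0))$, and $\E\,G^*(g_v(0))=\int G^*d\nu+\negl$.
\end{proof}

For $x\in\R^d$ define the localized vectors $v_i(x)\in L^2(Y)$ and the numbers $\beta(x)$ by
\[
v_i(x)(y,\zeta)=\Big(\frac{\phi_{5k}(y-x)}{\bar E_i}\Big)^{1/2}S_{K_i}(y,\zeta),\qquad\beta(x)=\int\frac{\phi_{5k}(y-x)}{\rho(y)}\,d\nu(y).
\]
Isometries act on $L^2(Y)$ by $\gamma v=v\circ\gamma^{-1}$. We say that $i$ is \emph{active at} $x$ if $\|v_i(x)\|^2\ge0.9$.

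\begin{lem}\label{lem:good}
There is a set $\cX\subset B$ with $\int_\cX\rho\ge1-7\eta$ such that:
\begin{enumerate}
\item[(a)] if $x\in\cX$, then $|\beta(x)-1|\le0.05$ and all but at most $L^{3/2}$ indices are active at $x$;
\item[(b)] $\sum_i\int_\cX\|\gamma_jv_i(x)-v_i(\gamma_jx)\|^2\rho(x)\,dx=O(k^{-3})$ for $j=2,3$.
\end{enumerate}
\end{lem}
\begin{proof}
Whenever $\phi_{5k}(y-x)\ne0$, we have $\rho(y)/\rho(x)=1+O(e^{-2k})$. So \eqref{eq:flat} gives $\int|\beta-1|\rho=O(k^{-b})$. For the same reason,
\[
\int\big(\beta(x)-\|v_i(x)\|^2\big)\rho(x)\,dx=1-\cE(K_i)/\bar E_i+O(e^{-2k}).
\]
By Lemma \ref{lem:dom}, $\|v_i(x)\|^2\le\beta(x)+\negl$ for all $x$. Summing over $i$ and using Lemma \ref{lem:select} and Markov's inequality, we see that the conditions in (a), and the condition $x\in B$, fail on a set of $\rho$-measure $o(1)$.

Put $q_j=(w_1/P\rho)\circ g_j$, that is, $q_j(x)=p_1r_1^{-d}\rho(\gamma_jx)/P\rho(g_jx)$. By \eqref{eq:flat}, $\rho(\gamma_jx)\ge\rho(x)/2$ outside a set of $\rho$-measure $2\eta$. By Markov's inequality, $P\rho(g_jx)\le\eta^{-1}r_j^{-d}\rho(x)$ outside a set of $\rho$-measure $\eta$. So we may also require $q_2,q_3\ge p_1\eta/2$ on $\cX$.

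Keep only the term $(1,j)$ of $D_{K_i+\ell_1}$ and change variables by $g_j$. As $\ell_j=\ell_1$, we obtain
\[
\|D_{K_i+\ell_1}\|_1\ge p_j\int_Y\rho\,q_j\,|S_{K_i}\circ\gamma_j-S_{K_i}|^2 .
\]
Since $\log(\rho q_j)$ is $O(e^{3k})$-Lipschitz, $\int_\cX\phi_{5k}(y-x)\rho(x)\,dx=O(\rho(y)q_j(y))$. Hence the $i$-th term in (b) is $O(\|D_{K_i+\ell_1}\|_1/\bar E_i)$, and Lemma \ref{lem:select} applies.
\end{proof}

\subsection{Almost orthogonality}

Regard $\mathcal H=L^2(Y)\oplus\R$ as a real Hilbert space, with isometries acting trivially on $\R$. For $v\in L^2(Y)$, let $\tilde v\in\mathcal H$ be the unit vector in the direction of $(v,\max\{0,1/2-\|v\|\})$. The map $v\mapsto\tilde v$ is Lipschitz and equivariant. Put
\[
c_i(x,\gamma)=\langle\gamma\tilde v_i(x),\tilde v_i(\gamma x)\rangle\in[-1,1].
\]
Give the isometry group the left-invariant metric $\sup_{y\in B}|\gamma y-\gamma'y|$. It is comparable to the Euclidean metric on the coefficients. With $\alpha$ from Lemma \ref{lem:slab}, fix $C_1$ such that $\alpha(C_1-1)/2\ge2(d^2+d)+1$, and let $\delta_i=\exp(-k_i+C_1T)$.

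\begin{lem}\label{lem:bessel}
Let $i$ be active at $x\in\cX$. Let $\Sigma$ be a $\delta_i$-separated set of isometries contained in a ball of radius $\delta_{i-1}$. Then $\sum_{\gamma\in\Sigma}c_i(x,\gamma)^2\le1.3$.
\end{lem}
\begin{proof}
Let $g$ be the centre of the ball, and write $\Sigma=\{gu_1^{-1},\dots,gu_J^{-1}\}$. Then $J=O(e^{(d^2+d)T})$. The $u_j$ are within $\delta_{i-1}$ of the identity and are $c\delta_i$-separated. Let $a_j$ be real numbers with $\sum a_j^2=1$. By (W4),
\[
\Big\|\sum_ja_j\,u_j^{-1}v_i(x)\Big\|^2=\frac1{\bar E_i}\int G\,m_{K_i}+\negl,\qquad
G=\frac{\phi_{5k}(y-x)}{\rho(y)}\Big|\sum_ja_j\,e^{\sqrt{-1}\,e^{K_i}\zeta\cdot(u_jy-y)}\Big|^2 .
\]
Lemma \ref{lem:dom} applies to $G$, because $e^{K_i}\delta_{i-1}=e^{O(T)}$. Since $\widehat\sigma(\xi)=O(|\xi|^{-1})$,
\[
G^*(y)\le\frac{\phi_{5k}(y-x)}{\rho(y)}\Big(1+\sum_{j\ne l}\min\Big\{1,\frac C{e^{K_i}|u_jy-u_ly|}\Big\}\Big).
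\]
Put $\epsilon=\exp(-(C_1-1)T/2)$, so that $e^{K_i}\delta_i\ge\epsilon^{-2}$. The affine map $u_j-u_l$ has supremum at least $c\delta_i$ on $B$. So the points of $B$ where $|u_jy-u_ly|\le\epsilon\delta_i$ lie within $O(\epsilon)$ of a hyperplane. By Lemma \ref{lem:slab}, each minimum has $\nu$-integral $O(\epsilon^\alpha)$. By the choice of $C_1$,
\[
\Big\|\sum_ja_j\,u_j^{-1}v_i(x)\Big\|^2\le\beta(x)+e^{O(k)}J^2\epsilon^\alpha+\negl\le1.1 .
\]
As $i$ is active, duality gives $\sum_{\gamma\in\Sigma}\langle\gamma\tilde v_i(x),v\rangle^2\le1.1/0.9$ for every unit vector $v\in\mathcal H$. Take $v=\tilde v_i(gx)$. The map $\tilde v_i$ is $e^{O(k)}$-Lipschitz, so $\tilde v_i(\gamma x)-v$ is negligible for $\gamma\in\Sigma$. The lemma follows.
\end{proof}

\subsection{The tensor product}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We derive a contradiction from the preceding lemmas. Define $F\in L^2(\R^d;\mathcal H^{\otimes2kM})$ by
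\[
F(x)=\mathbf 1_\cX(x)\sqrt{\rho(x)}\;\bigotimes_{i=1}^M\tilde v_i(x)^{\otimes2k}.
\]
The isometry group acts orthogonally on this space, moving $x$ and acting on each factor. We have $\|F\|\le1$ and
\begin{equation}\label{eq:coef}
\langle\gamma F,F\rangle=\int_{\cX\cap\gamma^{-1}\cX}\sqrt{\rho(x)\rho(\gamma x)}\;\prod_{i=1}^Mc_i(x,\gamma)^{2k}\,dx .
\end{equation}

\emph{Lower bound.} We have
\[
1-\prod_ic_i(x,\gamma)^{2k}\le2k\sum_i(1-c_i(x,\gamma))=O(k)\sum_i\|\gamma v_i(x)-v_i(\gamma x)\|^2 .
\]
By \eqref{eq:flat}, the set $\cX\cap\gamma_j^{-1}\cX$ has $\rho$-measure at least $1-15\eta$, and replacing the square root in \eqref{eq:coef} by $\rho(x)$ costs at most $\eta$. Lemma \ref{lem:good}(b) now gives
\[
\langle\gamma_jF,F\rangle\ge1-16\eta-O(k^{-2})\ge1-17\eta\qquad(j=2,3).
\]
Let $\mu$ be the law after $2n$ steps of the simple random walk generated by $\gamma_2,\gamma_3$. The averaging operator of this walk is self-adjoint. Jensen's inequality for its spectral measure yields
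\begin{equation}\label{eq:lower}
\sum_\gamma\mu(\gamma)\langle\gamma F,F\rangle\ge(1-17\eta)^{2n}.
\end{equation}

\emph{Upper bound.} Fix $x\in\cX$. For $0\le i\le M$ let
\[
Z_i=\sup_{\mathcal B}\ \sum_{\gamma\in\mathcal B}\mu(\gamma)\prod_{l>i}c_l(x,\gamma)^{2k},
\]
where $\mathcal B$ ranges over closed balls of radius $\delta_i$. If $\gamma,\gamma'$ lie in one ball of radius $\delta_M$, then the rotation part of $\gamma^{-1}\gamma'$ is within $O(\delta_M)\le\exp(-(4n)^{b_0})$ of the identity. Lemma \ref{lem:tits} therefore gives $Z_M^2\le(1-\tau)^{4n}$.

Consider the points of $\supp\mu$ in a ball of radius $\delta_{i-1}$. Repeatedly select a remaining point with the largest $|c_i(x,\gamma)|$, and discard all points within $\delta_i$ of it. The selected set $\Sigma$ is $\delta_i$-separated, and the sum defining $Z_{i-1}$ is at most $Z_i\sum_{\gamma\in\Sigma}c_i(x,\gamma)^{2k}$. In all cases this gives $Z_{i-1}\le e^{O(T)}Z_i$. If $i$ is active at $x$, then by Lemma \ref{lem:bessel} at most one point of $\Sigma$ has $c_i^2>0.7$, and
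\[
Z_{i-1}\le(1+1.3\cdot0.7^{\,k-1})\,Z_i .
\]
Since $M$ is polynomial in $k$, Lemma \ref{lem:good}(a) gives $Z_0\le\exp(O(TL^{3/2}))(1-\tau)^{2n}$.

The isometries with $\gamma x\in B$ are covered by $\exp(O(L^2))$ balls of radius $\delta_0$. Also $TL^{3/2}\le L^2$. So \eqref{eq:coef} and \eqref{eq:lower} imply
\[
(1-17\eta)^{2n}\le\exp(O(L^2))\,(1-20\eta)^{2n}.
\]
As $n=L^3$, this is false for large $k$.
\end{proof}

\section{Proof of Theorem \ref{thm:stable}}

Let $\ba$ be as in the theorem; in particular $\nu$ is absolutely continuous. The surplus of entropy is used in the following lemma.

\begin{lem}\label{lem:twins}
There are words $a_1,a_2,a_3$ of the same type such that the isometries $\gamma_j=g_{a_1}^{-1}g_{a_j}$, $j=2,3$, satisfy $\|\gamma_j\nu-\nu\|_1\le\eta/10$, and their rotation parts generate a free group of rank two.
\end{lem}
\begin{proof}
Take a type of length $N$ whose letter frequencies tend to $p$ as $N\to\infty$. Its words have a common ratio $\bar r$, and their number is $\bar r^{\,-s+o(1)}$, where $s=s(r,p)>d$. Fix $\epsilon>0$. Sort these words into $O_\epsilon(\bar r^{\,-d})$ classes, according to $U_a$ up to $\epsilon$ and $g_a(0)$ up to $\epsilon\bar r$. Some class has exponentially many words.

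Within a class, $g_a^{-1}g_{a'}$ is $O(\epsilon)$-close to the identity. Isometries act continuously on $L^1$, so the first requirement holds if $\epsilon$ is small. Fix distinct $a_1,a_2$ in the large class. The centralizer of $a_1^{-1}a_2$ in the free group is cyclic, so it has $O(N)$ elements of length at most $2N$. Hence the class contains $a_3$ such that $a_1^{-1}a_3$ does not commute with $a_1^{-1}a_2$. Two non-commuting elements of a free group generate a free group of rank two.
\end{proof}

Replace every system near $\ba$ by its $N$-th iterate, listing $a_1,a_2,a_3$ first. This does not change the measures. These three words have equal ratios for all parameters, because they have the same type. By Lemmas \ref{lem:slab}, \ref{lem:equi} and \ref{lem:tits}, the iterates of the systems in a small compact neighbourhood of $\ba$ satisfy Assumption \ref{ass}.

Choose an integer $k_*$ so large that Proposition \ref{prop:step} applies for all $k\ge k_*$, that $e^{-k}\le(k+1)^{-b(b+1)}$ for these $k$, and that $\sum_{l\ge k_*}l^{-b-1}\le\eta/8$. Since $\nu*\Phi_k\to\nu$ in $L^1$ and $A_\ba(k)=O(k^{-b-2})$, we may also arrange that at $\ba$
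\[
\|\gamma_j(\nu*\Phi_{k_*})-\nu*\Phi_{k_*}\|_1<\eta/4,\qquad A(l)<l^{-b-1}\quad(l=k_*,\dots,k_*^b).
\]
These finitely many inequalities persist in a neighbourhood of $\ba$.

Fix any parameter in that neighbourhood. We show by induction that $A(l)\le l^{-b-1}$ for all integers $l\ge k_*$. Let $l>k_*^b$ and $k=\lfloor l^{1/b}\rfloor$, so that $k_*\le k<l$. The induction hypothesis gives $A(k)\le k^{-b-1}$ and $\|\nu*\Phi_k-\nu*\Phi_{k_*}\|_1\le\eta/8$. So both hypotheses of Proposition \ref{prop:step} hold, and
\[
A(l)\le A(k^b)\le e^{-k}\le l^{-b-1}.
\]
This closes the induction. It also shows that $A(l)\le\exp(1-l^{1/b})$ for $l>k_*^b$, which proves the theorem. \qed

\section{Typical smoothness}

This section proves Theorem \ref{thm:typical} and is independent of the previous two. Let $r=\lambda\varrho$, and write $\nu_\lambda$ for the measure. For a finite word put $X_w=g_w(0)$, and let dots denote derivatives in $\lambda$. For finite or infinite $w$, the function $X_w$ is a power series in $\lambda$ with bounded coefficients, and
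\begin{equation}\label{eq:jet}
X_{vw}=X_v+r_vU_vX_w,\qquad\dot X_{vw}=\dot X_v+r_vU_v\big(\dot X_w+|v|X_w/\lambda\big).
\end{equation}
If $a\ne a'$ have the same length and longest common prefix $v$, then $X_a-X_{a'}=r_vU_vf$ with $f\in\mathcal F$. Here $\mathcal F$ is the class of $\R^d$-valued power series with coefficients bounded by $2\max|t_i|$ and with $|f(0)|\ge\min_{i\ne j}|t_i-t_j|>0$.

It suffices to work on a compact interval $I^*\subset(0,1)$ on which $s>d$. Fix $\kappa\in(0,1)$ with $(1-\kappa)s>d+2\kappa$ on $I^*$. Hochman's theorem \cite[Theorem 1.10]{H2} applies to real-analytic families with irreducible linear parts in which $X_\omega-X_{\omega'}\not\equiv0$ for $\omega\ne\omega'$. It states that the dimension is $\min\{d,s\}$ for almost every parameter. Together with exact dimensionality \cite{FH}, it shows that for almost every $\lambda\in I^*$
\begin{equation}\label{eq:dim}
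\lim_{\delta\to0}\frac{\log\nu_\lambda(B(x,\delta))}{\log\delta}=d\qquad\text{for $\nu_\lambda$-almost every }x .
\end{equation}

\subsection{Tangencies are rare}

\begin{lem}\label{lem:remez}
There is $Q\ge1$ such that the following hold for all $f\in\mathcal F$ and small $\epsilon>0$.
\begin{enumerate}
\item[(a)] The set $\{\lambda\in I^*:|f|\le2\epsilon\}$ has measure $O(\epsilon^{1/Q})$.
\item[(b)] Let $J\subset I^*$ be an interval on which $|f|\le2\epsilon$, with equality at an endpoint. For $\Gamma\ge1$, the set $\{\lambda\in J:|f|\le\epsilon,\ |\dot f|\le\Gamma\epsilon\}$ has measure $O((\Gamma\epsilon^{1/Q})^{1/Q}|J|)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F$ be the sum of the squares of the coordinates of $f$. We may assume that $F\le4\epsilon^2$ somewhere on $I^*$, whereas $F(0)$ is bounded below. So $F$ and $\dot F$ belong to compact families of holomorphic functions on the unit disc that do not contain $0$. Dividing out zeros and using Rouch\'e's theorem, we see that each of them is comparable in modulus on $I^*$ to a monic polynomial of degree at most some fixed $Q$. This gives (a).

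If the set in (b) is non-empty, then $\max_J|\dot F|\ge3\epsilon^2/|J|$. On that set $|\dot F|\le2\Gamma\epsilon^2\le\Gamma|J|\max_J|\dot F|$. The Remez inequality states that a polynomial of degree at most $Q$ is smaller than $\xi$ times its maximum modulus on $J$ only on a proportion $O(\xi^{1/Q})$ of $J$. Apply it with $\xi=O(\Gamma|J|)$, and bound $|J|$ by (a).
\end{proof}

Put $c=\kappa/(8Q^2)$, and fix $\eps>0$ small in terms of $c$ and $d$. Let $\chi(\lambda)=\sum_ip_i\ell_i$. It suffices to treat an interval $I\subset I^*$ so short that $|\chi/\chi_0-1|\le\eps$ on $I$, where $\chi_0$ is one of the values of $\chi$ there.

For large $N$ put $\delta=\exp(-(1-3\eps)\chi_0N)$. Let $\cT$ be the set of words $a$ of length $N$ such that, with $u$ the prefix of $a$ of length $\lfloor(1-\kappa)N\rfloor$,
\[
r_a\le\delta/N^2\quad\text{and}\quad r_u\ge\delta^{1-\kappa/2}\quad\text{on }I,\qquad p_u\le\delta^{d+\kappa}.
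\]
By the law of large numbers, $\PP(\cT)\to1$ as $N\to\infty$. For $\theta\in S^{d-1}$, call $a$ \emph{$(\lambda,\theta)$-good} if $a\in\cT$ and
\begin{align}
\PP\{a'\in\cT:|X_a-X_{a'}|\le\delta\}&\le\delta^{d-\eps},\label{eq:g1}\\
\PP\{a'\in\cT:|X_a-X_{a'}|\le\delta,\ |\theta\cdot(\dot X_a-\dot X_{a'})|\le\delta\}&\le\delta^{d+c}.\label{eq:g2}
\end{align}

\begin{lem}\label{lem:one}
For almost every $\lambda\in I$ there are arbitrarily large $N$ such that the pairs $(a,\theta)$ for which $a$ is not $(\lambda,\theta)$-good have $\PP\times\sigma$-measure less than $\eps$.
\end{lem}
\begin{proof}
It is enough to show that the measure of the bad triples $(a,\lambda,\theta)$ tends to $0$. For $a\in\cT$ define
\[
H_a=\big\{\lambda\in I:\PP\{a'\in\cT:|X_a-X_{a'}|\le4\delta\}\le\delta^{d-\eps}\big\}.
\]
The probability here is at most $\nu_\lambda(B(X_\omega,5\delta))$ for every $\omega$ beginning with $a$. So \eqref{eq:dim} gives $\sum_{a\in\cT}p_a|I\setminus H_a|\to0$. Let $H_a^*$ consist of those $\lambda\in H_a$ for which every interval $J\subset I$ containing $\lambda$ satisfies $|J\cap H_a|\ge|J|/2$. By the maximal inequality, $|I\setminus H_a^*|=O(|I\setminus H_a|)$. Condition \eqref{eq:g1} holds on $H_a^*$.

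The words $a'$ beginning with $u$ contribute at most $\delta^{d+\kappa}$ to \eqref{eq:g2}. For any other $a'\in\cT$, consider the set of tangencies
\[
\Omega_{a'}=\{\lambda\in H_a^*:|X_a-X_{a'}|\le\delta,\ |\dot X_a-\dot X_{a'}|\le\delta^{1-2c}\}.
\]
Write $X_a-X_{a'}=r_vU_vf$ as above, and cut $I$ into intervals $I'$ of length comparable to $N^{-2}$. On each $I'$ we have $\bar r\le r_v\le2\bar r$ for some $\bar r\ge\delta^{1-\kappa/2}$. Put $\epsilon=\delta/\bar r\le\delta^{\kappa/2}$. On $\Omega_{a'}\cap I'$ we have $|f|\le\epsilon$ and $|\dot f|\le2\delta^{-2c}\epsilon$.

Let $J$ be a component of $\{\lambda\in I':|f|<2\epsilon\}$ that meets $\Omega_{a'}$. By Lemma \ref{lem:remez}(a), $J\ne I'$. Part (b) of that lemma and the choice of $c$ give
\[
|\Omega_{a'}\cap J|=O(\delta^{2c}|J|)=O(\delta^{2c}|J\cap H_a|).
\]
On $J$ we have $|X_a-X_{a'}|\le4\delta$. Summing over $J$ and $a'$ and using the definition of $H_a$, we get $\sum_{a'}p_{a'}|\Omega_{a'}|=O(\delta^{d+2c-\eps})$.

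Finally, if $|\dot X_a-\dot X_{a'}|>\delta^{1-2c}$, then $|\theta\cdot(\dot X_a-\dot X_{a'})|\le\delta$ only for $\theta$ in a set of measure $O(\delta^{2c})$. Altogether, the integral of the left side of \eqref{eq:g2} over $H_a^*\times S^{d-1}$ is $O(\delta^{d+2c-\eps})$. Markov's inequality finishes the proof.
\end{proof}

\subsection{From one scale to all scales}

Below, constants implied in exponents $O(\eps)$ depend only on $d$.

\begin{lem}\label{lem:multi}
Almost every $\lambda_0\in I$ has a neighbourhood $I_0\subset I$ with the following property. There are $N$, $c'>0$, and sets $\cG_n$ of words of length $n$, for all large multiples $n$ of $N$, with $\PP(\cG_n)\ge1-e^{-c'n}$. Writing $\varsigma=e^{-\chi_0n}$, we have $\varsigma^{1+2\eps}\le r_w\le\varsigma^{1-2\eps}$ for $w\in\cG_n$ and $\lambda\in I_0$. Moreover, for all $\lambda\in I_0$, $x\in\R^d$, $y\in\R$ and $\theta\in S^{d-1}$,
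\begin{align}
\PP\{w\in\cG_n:|X_w-x|\le\varsigma\}&\le\varsigma^{d-O(\eps)},\label{eq:m1}\\
\PP\{w\in\cG_n:|X_w-x|\le\varsigma,\ |\theta\cdot\dot X_w-y|\le\varsigma\}&\le\varsigma^{d+c-O(\eps)}.\label{eq:m2}
\end{align}
\end{lem}
\begin{proof}
Take $\lambda_0$ and a large $N$ as in Lemma \ref{lem:one}, and fix a finite $\delta^2$-net in $S^{d-1}$. Write a word of length $n=lN$ as $w=a_1\dots a_l$, with blocks of length $N$, and put $\theta_j=U_{a_1\dots a_{j-1}}^{-1}\theta$. Let $\cG_n$ consist of the words that satisfy the stated bounds for $r_w$ on $I$ and have the following property: for each $\theta$ in the net, $a_j$ is $(\lambda_0,\theta_j)$-good for all but at most $3\eps l$ indices $j$.

The indicator of the bad pairs $(a,\theta)$ is upper semicontinuous, so it lies below a continuous function $\beta(a,\theta)$ with mean less than $2\eps$. By Lemma \ref{lem:equi}, there is $J$ such that the conditional expectation of $\beta(a_j,\theta_j)$ given $a_1,\dots,a_{j-J}$ is always less than $2\eps$. Apply Azuma's inequality in each residue class modulo $J$, and also to $\log r_w$. This shows that $1-\PP(\cG_n)$ is exponentially small.

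By a covering argument, it suffices to prove \eqref{eq:m2} with radius $\varsigma^{1+3\eps}$ in place of $\varsigma$. Suppose that $vaw$ and $va'w'$ both belong to this smaller event, where $v$ consists of $j-1$ blocks and $a,a'\in\cT$. By \eqref{eq:jet},
\[
|X_{aw}-X_{a'w'}|+|U_v^{-1}\theta\cdot(\dot X_{aw}-\dot X_{a'w'})|=O(n\varsigma^\eps).
\]
Deleting $w$ and $w'$ changes these quantities by $O(\delta/N)$. Replacing $\theta$ by the nearest point of the net and $\lambda$ by $\lambda_0$ changes them by $O(\delta^2)$, if $I_0$ is small. So for large $n$, the word $a'$ is counted in \eqref{eq:g2} for $a$ at $(\lambda_0,\theta_j)$.

Consequently, the good blocks that can follow a given $v$ in a word of the event have total probability at most $\delta^{d+c}$. Summing over the possible sets of good positions bounds the probability of the event by $2^l\delta^{(d+c)(1-3\eps)l}$. For large $N$ this is at most $\varsigma^{d+c-O(\eps)}$. The same argument with \eqref{eq:g1} proves \eqref{eq:m1}.
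\end{proof}

\subsection{Conclusion of the proof}

Let $I_0$ be as in Lemma \ref{lem:multi}. For a large integer $k$, choose a multiple $n$ of $N$ such that $\varsigma^4$ is comparable to $e^{-k}$. Put $h=\varsigma^{3+4\eps}$, and fix $\lambda$ with $[\lambda-h,\lambda+h]\subset I_0$.

For $w\in\cG_n$, let $\mu_w$ be the image under $\omega\mapsto X_{w\omega}(\lambda)$ of the restriction of $\PP$ to $\{\omega|3n\in\cG_{3n}\}$. It is supported within $O(\varsigma^{1-2\eps})$ of $X_w$. By \eqref{eq:m1} for $\cG_{3n}$, it gives mass at most $\varsigma^{3d-O(\eps)}$ to each ball of radius $e^{-k}$. Hence $F_w=\Delta_k\mu_w$ satisfies
\begin{equation}\label{eq:L2}
\|F_w\|_2^2\le\|F_w\|_1\|F_w\|_\infty\le\varsigma^{-d-O(\eps)} .
\end{equation}
For $|u|\le1$, Taylor's formula and \eqref{eq:jet} give
\[
X_{w\omega}(\lambda+hu)=X_{w\omega}(\lambda)+hu\dot X_w(\lambda)+O(e^{-k}\varsigma^\eps).
\]
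Therefore $\Delta_k\nu_{\lambda+hu}$ is within $O(e^{-c'n}+\varsigma^\eps)$ in $L^1$ of
\[
G_u(x)=\sum_{w\in\cG_n}p_w\,F_w(x-hu\dot X_w).
\]

Take a smooth function $\vartheta\ge0$ supported in $[-1,1]$ with $\vartheta\ge1$ on $[-1/2,1/2]$. Expand $\int\|G_u\|_2^2\,\vartheta(u)\,du$ as a sum over pairs $w,w'$. The pairs with $|X_w-X_{w'}|>\varsigma^{1-5\eps}$ contribute $O(e^{-k})$ in total, by the rapid decay of $\Phi$. By Plancherel's theorem, any other pair contributes at most
\[
p_wp_{w'}\int\big|\widehat\vartheta\big(h\xi\cdot(\dot X_w-\dot X_{w'})\big)\big|\,|\widehat F_w(\xi)|\,|\widehat F_{w'}(\xi)|\,d\xi .
\]
Here $|\xi|\ge e^k$. By the rapid decay of $\widehat\vartheta$, the frequencies with $|\xi\cdot(\dot X_w-\dot X_{w'})|>\varsigma^{1-5\eps}|\xi|$ again contribute $O(e^{-k})$. For the remaining ones, use $2|\widehat F_w\widehat F_{w'}|\le|\widehat F_w|^2+|\widehat F_{w'}|^2$. For fixed $w$ and $\xi$, the words $w'$ that remain have probability at most $\varsigma^{d+c-O(\eps)}$, by \eqref{eq:m2} with $\theta=\xi/|\xi|$. With \eqref{eq:L2} we obtain
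\[
\int\|G_u\|_2^2\,\vartheta(u)\,du\le\varsigma^{c-O(\eps)}\le\varsigma^{c/2}.
\]

Outside a fixed ball, $G_u$ has $L^1$ norm $O(e^{-k})$. So the average of $\|\Delta_k\nu_{\lambda'}\|_1$ over $|\lambda'-\lambda|\le h/2$ is exponentially small in $k$. The same then holds for its integral over any compact interval in the interior of $I_0$. By the Borel--Cantelli lemma, $\|\Delta_k\nu_\lambda\|_1$ decays exponentially along the integers for almost every $\lambda\in I_0$. Real $k'$ are covered by the identity $\Delta_{k'}=\sum_{|k-k'|\le3}\Delta_{k'}\Delta_k$. Countably many of the neighbourhoods $I_0$ cover almost all of $I$, and Theorem \ref{thm:typical} follows. \qed

\section{Absolute continuity of self-similar measures}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cU$ be the set of parameters in $\mathcal R$ having a neighbourhood on which $A(k)=O(\exp(-k^{1/b}))$ uniformly. It is open. On $\cU$, the functions $\nu_\ba*\Phi_k$ depend continuously on $\ba$ and converge in $L^1$ locally uniformly. This proves (i).

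Fix $t$, $p$ and $U$ as in (ii). By Theorems \ref{thm:typical} and \ref{thm:stable}, almost every super-critical point of each ray $r=\lambda\varrho$ belongs to $\cU$. Integrating over the rays gives (ii). Almost every $U$ is free and dense, and almost every $t$ has distinct entries. So $\mathcal R\setminus\cU$ is a null set. It is closed in $\mathcal R$, hence nowhere dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
If $\sum_ir_i^d>1$, then $s(r,p)>d$ when $p_i$ is proportional to $r_i^d$, and hence also for some rational $p$. By Theorem \ref{thm:main}(ii), applied to every rational $p$, the projection of $\cU$ to the coordinates $(r,U,t)$ has full measure in this region. The projection is open, and each of its attractors supports an absolutely continuous measure.
\end{proof}

\end{document}
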